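\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\bMgn}{\overline{\mathcal M}_{g,n}}
\newcommand{\FSop}{\mathbf{FS}^{\rm op}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{notation}{Notation}

\title[Stability in the genus]{Stability in the genus for the homology of Deligne--Mumford compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Attaching a fixed elliptic curve at a marked point defines a map $\bM_{g-1,n+1}\to\bMgn$. We prove that this map is surjective on $H_i(-,\bQ)$ for $0<i<g$ and every $n$. This range is half again as large as Harer's stable range for the open moduli space. We also determine the relations among these generators, and all higher syzygies, in linear ranges independent of $n$. In particular, for $g>3i/2+1$ the group $H^i(\bMgn,\bQ)$ is an explicit equalizer of cohomology groups in genus $g-1$ and $g-2$. As applications, every tautological cycle of dimension less than $g/2$ is rationally equivalent to one supported on curves with an elliptic tail, and every subvariety of codimension $c<g/2$ contains a curve with $g-2c$ prescribed elliptic tails.
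\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the way in which $H_i(\bMgn,\bQ)$ depends on the genus when $i$ is fixed. For the open moduli space the answer is Harer's theorem: the homology is eventually constant \cite{Har85}. For the Deligne--Mumford compactification it is not, since already the second Betti number grows with $g$. The same difficulty arises when $n$ varies. There Tosteson \cite{Tos} found the right substitute: for fixed $g$ and $i$, all classes come from finitely many by attaching rational tails.

We prove that attaching elliptic tails plays this role for the genus. Here an \emph{elliptic tail} is an unmarked subcurve of arithmetic genus one that meets the rest of the curve in a single node. We begin with some consequences.

\begin{thm}\label{applications}
Let $0<i<g$ and $n\geq 0$.
\begin{enumerate}
\item Attaching $g-i$ copies of a fixed elliptic curve induces an injection
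$$H^i(\bMgn,\bQ)\hookrightarrow H^i(\bM_{i,\,n+g-i},\bQ)^{\bS_{g-i}}.$$
In particular, a class of degree $i$ that vanishes on the divisor of curves with an elliptic tail is zero.
\item Let $i=2c$, and choose $E_1,\dots,E_{g-2c}\in\bM_{1,1}$. Every closed irreducible subvariety of $\bMgn$ of codimension $c$ contains a curve that has $E_1,\dots,E_{g-2c}$ as distinct elliptic tails.
\item Let $i=2d$. In the rational Chow group of $\bMgn$, every tautological class of dimension $d$ is obtained from a tautological class on $\bM_{g-1,n+1}$ by attaching a fixed elliptic tail.
\end{enumerate}
\end{thm}

\subsection{Main result}

Fix a pointed elliptic curve $E$, and let
$$\tau:\bM_{g-1,n+1}\to\bMgn$$
be the map that glues $E$ to the last marked point. Its image has codimension two. We call $\tau$ the \emph{tail map}.

\begin{thm}\label{main}
For $0<i<g$ and every $n\geq0$, the map
$$\tau_*:H_i(\bM_{g-1,n+1},\bQ)\to H_i(\bMgn,\bQ)$$
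is surjective.
\end{thm}

Tosteson's action of $\FSop$ is generated by relabelings and by the map $\bM_{g,n-1}\to\bMgn$ that attaches a rational curve carrying two markings. Adding the tail map gives finite generation in both variables at once.

\begin{thm}\label{fingen}
Let $i>0$. Under the tail map and the action of $\FSop$, the collection of all the groups $H_i(\bMgn,\bQ)$ is generated by the finitely many with $g\leq i$ and $g+n\leq 3i/2+1$.
\end{thm}

The range in Theorem \ref{main} cannot be improved by more than a factor of two.

\begin{prop}\label{failure}
For every $g\geq2$ and $n\geq0$, the map $\tau_*$ is not surjective in degree $2g-2$.
\end{prop}

So the first degree in which surjectivity fails lies between $g$ and $2g-2$. We do not determine it for general $g$; see \S\ref{questions}.

\begin{rmk}[Relation to the tautological ring]
Theorem $\star$ of Graber and Vakil \cite{GV} moves a tautological cycle of small dimension into the locus of curves with many rational components. It says nothing about how these components are arranged. Theorem \ref{applications}(3) prescribes part of the dual graph. Theorem \ref{main} does so for all homology classes, tautological or not.
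\end{rmk}

\subsection{Stability}

Two tails may be attached in either order, so $\tau_*$ has an evident kernel. For large $g$ there is no other. To state this, put
$$K_p(i;g,n)=\big(H_i(\bM_{g-p,n+p},\bQ)\otimes\sgn\big)_{\bS_p},$$
where $\bS_p$ permutes the last $p$ markings. The alternating sum of the tail maps at these markings makes $K_\bullet(i;g,n)$ a chain complex.

\begin{thm}\label{stability}
Let $i>0$ and $n\geq0$. Then $H_p(K_\bullet(i;g,n))=0$ whenever $g>3i/2+p$. In particular, for $g>3i/2+1$ the map $\tau^*$ gives an isomorphism
$$H^i(\bMgn,\bQ)\cong\big\{\beta\in H^i(\bM_{g-1,n+1},\bQ)\ :\ \tau^*\beta\text{ is fixed by }(n+1\ \ n+2)\big\}.$$
\end{thm}

\begin{rmk}
This isomorphism respects the action of $\bS_n$ and the Hodge structure, and it identifies $\tau^*$ with an inclusion. It can therefore be iterated. The groups $H^i(\bMgn,\bQ)$ in every genus are computed by linear algebra from those with $g\leq 3i/2+1$, their symmetric group actions, and the tail maps between them.
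\end{rmk}

\begin{notation}
We work with moduli stacks over $\mathbb C$. From now on, homology, cohomology and Chow groups have rational coefficients. We write $[n]=\{1,\dots,n\}$. The homology of $\bMgn$ is taken to be zero unless $g\geq0$ and $2g-2+n>0$.
\end{notation}

\subsection{Relation to other work}

Our starting point is \cite{Tos}. We take from it the idea of using the WDVV relation to rearrange a stratum until a chosen subgraph appears. In \cite{Tos} the genus is fixed, and the subgraph is found because a graph with many legs and few cycles is mostly a tree. Here the number of cycles grows, and a stratum need not contain any short cycle. Lemma \ref{straighten} is the new ingredient that deals with this.

The homology of $\cM_g$ is stable in degrees $i\leq(2g-2)/3$, by work of Harer, Ivanov, Boldsen and Randal-Williams; see \cite{Wahl}. Pikaart \cite{Pik} applied Harer stability to the strata of $\bMgn$ in order to study its cohomology in large genus. Ebert and Giansiracusa \cite{EG} constructed large families of torsion classes on the stack. Our proofs use neither Harer stability nor the Madsen--Weiss theorem.

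The closest precedent for Theorem \ref{main} is the work of Arbarello and Cornalba \cite{AC}. They deduced from Harer's computation of the virtual cohomological dimension \cite{Har86} that low degree cohomology injects into the cohomology of the normalized boundary. They also studied restriction to the divisor of irreducible nodal curves. When $E$ is nodal, the image of $\tau$ is a divisor inside that divisor. Their method underlies the recent computations in low degree surveyed in \cite{Pay}. It also underlies the theorem of Canning, Larson and Payne \cite{CLP} that homology of fixed degree is finitely generated under all tautological operations. Theorems \ref{main} and \ref{stability} use a single gluing map, and give relations as well as generators.

The complex $K_\bullet$ is modeled on the central stability complex of Putman \cite{Put} and the complex computing $\mathbf{FI}$-homology \cite{CE}. The resolution in \S\ref{syzygies} is the double Feynman transform of Getzler and Kapranov \cite{GK}.

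\subsection{Heuristic for Theorem \ref{main}}

This subsection is only a guide to the proof. By Harer's vanishing theorem, a class of degree $i$ can be pushed into the boundary until it is glued from a few moving pieces and many rigid rational components. A cycle of rigid components can be deformed into an elliptic tail. So we may suppose that the rigid components form trees. All of the genus is then carried by the moving pieces and the nodes on them.

A moving piece of homological degree $k$ can account for at most $k$ units of genus, with one exception. The piece $[\bM_{0,4}]$ has degree two and can account for three. This gives $g\leq 3i/2$, which is Harer's slope. To do better, we use the WDVV relation to transfer rigid components from smaller trees to larger ones. The process stops only when each $[\bM_{0,4}]$ touches rigid trees at no more than two of its four nodes. It then accounts for at most two units of genus, and $g\leq i$.

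\subsection{Structure of the paper}

In \S\ref{action} we set up the tail maps and prove Proposition \ref{failure}. In \S\ref{diagrams} we encode homology classes by diagrams, and in \S\ref{bounding} we prove the two combinatorial lemmas. The facts we need about $\cM_{g,n}$ are collected in \S\ref{prelim}. Theorems \ref{applications}, \ref{main} and \ref{fingen} are proved in \S\ref{generation}, and Theorem \ref{stability} in \S\ref{syzygies}. We end with questions in \S\ref{questions}.

\section{The action of elliptic tails}\label{action}

For a finite set $X$ and $x\in X$, let $\tau_x:\bM_{g-1,X}\to\bM_{g,X-x}$ attach $E$ at $x$. Since $\bM_{1,1}$ is connected, the induced map on homology does not depend on $E$, and $E$ may be nodal. Tail maps at different markings commute. Hence
$$d[y]=\sum_{j=1}^p(-1)^{j-1}\,[(\tau_{n+j})_*y],$$
with the remaining markings renumbered in order, defines a differential $K_p\to K_{p-1}$.

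We write $T\subseteq H_i(\bMgn)$ for the image of $\tau_*$, leaving $i,g,n$ implicit. Thus $H_0(K_\bullet)=H_i(\bMgn)/T$.

\begin{proof}[Proof of Proposition \ref{failure}]
We construct a nonzero class $\alpha\in H^{2g-2}(\bM_g)$ with $\tau^*\alpha=0$. This suffices, because forgetting the $n$ markings commutes with $\tau$ and is injective on cohomology.

Let $\rho:\overline{\mathcal R}_g\to\bM_g$ be the space of admissible double covers compactifying the space of connected \'etale double covers. We normalize $\rho_*$ so that $\rho_*1=2^{2g}-1$. The anti-invariant differentials on the cover form a bundle $\mathbb E^-$ of rank $g-1$. Let $\lambda_j$ be the Chern classes of the Hodge bundle, and set
$$\alpha=\rho_*c_{g-1}(\mathbb E^-)-3\lambda_{g-1}.$$

Take $E$ smooth. Over a general curve $C\cup E$ in the image of $\tau$, the covers correspond to pairs $(\eta_C,\eta_E)\neq(0,0)$ of two-torsion line bundles, each with multiplicity one. We examine $\mathbb E^-$ on the closures of the resulting families. If $\eta_E=0$, it has the trivial summand $H^0(E,\omega_E)$. If $\eta_C$ and $\eta_E$ are both nonzero, the residue at a node over $C\cap E$ gives a quotient line bundle with trivial square. In both cases $c_{g-1}(\mathbb E^-)=0$. For the three covers with $\eta_C=0$, the bundle $\mathbb E^-$ is the Hodge bundle of $C$. Therefore $\tau^*\alpha=3\lambda_{g-1}-3\lambda_{g-1}=0$.

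Over the locus of compact type, a cover is given by a torsion line bundle on the curve. Grothendieck--Riemann--Roch then shows that $\mathbb E^-$ has the same rational Chern classes there as the Hodge bundle. So $\alpha-(2^{2g}-4)\lambda_{g-1}$ vanishes on this locus. By \cite[Corollaire 8.2.8]{Del} it is pushed forward from $\bM_{g-1,2}$, where $\lambda_g$ vanishes. Thus $\alpha\lambda_g=(2^{2g}-4)\lambda_{g-1}\lambda_g$. This is nonzero, since $\int_{\bM_g}\lambda_{g-2}\lambda_{g-1}\lambda_g\neq0$ \cite{FP00}.
\end{proof}

\section{Stable graphs and diagrams}\label{diagrams}

For a stable graph $\Gamma$ of genus $g$ with $n$ legs, let $g_v$ be the genus of a vertex $v$ and $L_v$ its set of half-edges, legs included. Put $\bM_\Gamma=\prod_v\bM_{g_v,L_v}$. A \emph{decoration} of $\Gamma$ is a choice of classes $x_v\in H_{k_v}(\bM_{g_v,L_v})$. The \emph{class} of the decorated graph is the pushforward of $\bigotimes_v x_v$ along the gluing map $\bM_\Gamma\to\bMgn$. We call $v$ \emph{moving} if $k_v>0$ and \emph{rigid} if $k_v=0$.

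It is convenient to record the rigid vertices by a set partition.

\begin{defn}
A \emph{diagram} with $n$ markings consists of the following.
\begin{itemize}
\item A nonempty finite set $V$ of moving vertices $(g_v,L_v,x_v)$.
\item A partition $P$ of $[n]\sqcup\bigsqcup_{v\in V}L_v$ into blocks with at least two elements.
\end{itemize}
A block is \emph{small} if it has two elements, and \emph{big} otherwise. We form a decorated graph as follows. A small block becomes an edge or a leg. A big block becomes a rigid vertex of genus zero, decorated by the class of a point, which carries the markings in the block and is joined to each half-edge in the block. We require this graph to be connected, and write $[P]$ for its class.
\end{defn}

The degree of a diagram is $i=\sum_{v\in V}k_v$. Put
$$c_v=g_v+|L_v|-1.$$
The incidence graph of vertices and blocks has $|V|+|P|$ vertices and $\sum|L_v|$ edges, where $|P|$ is the number of blocks. So the genus of the diagram is
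\begin{equation}\label{genus}
g=1-|P|+\sum_{v\in V}c_v .
\end{equation}
The partition is empty only if $n=0$ and $V$ is a single vertex without half-edges.

\begin{lem}\label{rigid}
Consider a decorated graph of degree $i>0$ whose rigid vertices all have genus zero. If the subgraph spanned by the rigid vertices contains a cycle or a loop, then the class of the graph lies in $T$. Otherwise it is a multiple of the class of the diagram obtained by contracting all edges between rigid vertices.
\end{lem}

\begin{proof}
A connected component of the rigid subgraph is a stable graph of some genus $h$ with $m$ legs. At least one of these legs is joined to a moving vertex. The component contributes a multiple of the class of a point of $\bM_{h,m}$, and we may use any point. If $h=0$ for every component, we get the stated diagram. If $(h,m)=(1,1)$, we use the point $E$. If $h\geq1$ and $(h,m)\neq(1,1)$, we use a point in the image of $\tau:\bM_{h-1,m+1}\to\bM_{h,m}$. In the last two cases the resulting gluing map to $\bMgn$ factors through $\tau$.
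\end{proof}

A vertex is \emph{quartic} if it has genus zero, four half-edges, and decoration $[\bM_{0,4}]$. This decoration is invariant under all permutations of the half-edges.

Let $Q$ be a partition as in a diagram, in which one vertex has genus zero, five half-edges $a,b,c,d,e$, and no decoration yet. For two of these half-edges $x,y$, let $D_{xy}\subset\bM_{0,5}$ be the boundary divisor where $x$ and $y$ come together. Write $[Q_{xy}]$ for the class obtained by decorating the vertex with $[D_{xy}]$. The WDVV relation on $\bM_{0,5}$ \cite{Keel} gives
\begin{equation}\label{wdvv}
[Q_{ab}]+[Q_{cd}]=[Q_{ac}]+[Q_{bd}].
\end{equation}
Since $D_{xy}\cong\bM_{0,3}\times\bM_{0,4}$, Lemma \ref{rigid} describes each term.
\begin{itemize}
\item If $x$ and $y$ lie in the same block of $Q$, then $[Q_{xy}]\in T$.
\item Otherwise $[Q_{xy}]$ is the class of a diagram $Q_{xy}$. It is obtained by merging the blocks of $x$ and $y$ and replacing $x,y$ by a single half-edge, so that the vertex becomes quartic.
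\end{itemize}

\section{Bounding diagrams}\label{bounding}

Call a diagram \emph{reduced} if every quartic vertex has at most two half-edges in big blocks. The first lemma says that reduced diagrams suffice modulo $T$. The second says that they have many blocks.

\begin{lem}\label{straighten}
Modulo $T$, the class of a diagram is a linear combination of classes of reduced diagrams with the same moving vertices.
\end{lem}

\begin{proof}
For a block $Y$ put $u(Y)=|Y|-1$, and define the weight of a partition by
$$w(P)=\sum_{Y\in P}u(Y)^2 .$$
There are finitely many partitions of a given set. So it is enough to show that if $P$ is not reduced, then $[P]$ is congruent modulo $T$ to a linear combination of diagrams with the same moving vertices and larger weight.

Let $v$ be a quartic vertex with half-edges $h,c,d,e$, where $h,c,d$ lie in big blocks. Choose the names so that the block $Y$ of $h$ is no larger than the blocks of $c$ and $d$. If exactly one of $c,d$ lies in $Y$, let it be $c$.

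As $|Y|\geq3$, we can write $Y-h=A\sqcup B$ with $A$ and $B$ nonempty. We do this so that $c\in A$ if $c\in Y$, and $d\in B$ if $d\in Y$. Now replace $h$ by two half-edges $a,b$, and replace $Y$ by the two blocks $A\cup\{a\}$ and $B\cup\{b\}$. This gives a partition $Q$ with $Q_{ab}=P$, to which \eqref{wdvv} applies.

Write $u_x$ for the value of $u$ on the block of $Q$ that contains $x$. Then $u_a,u_b\geq1$ and $u_a+u_b=u(Y)$. If $x$ and $y$ are in different blocks, then $u$ takes the value $u_x+u_y$ on the merged block of $Q_{xy}$. Hence
$$w(Q_{xy})=w(Q)+2u_xu_y .$$
There are three cases.

\emph{Neither $c$ nor $d$ lies in $Y$.} Then $u_c,u_d\geq u_a+u_b$. So each of $u_cu_d$, $u_au_c$ and $u_bu_d$ exceeds $u_au_b$. Each term of \eqref{wdvv} other than $[Q_{ab}]$ therefore lies in $T$ or has larger weight than $P$.

\emph{Only $c$ lies in $Y$.} Then $a$ and $c$ share a block, so $[Q_{ac}]\in T$ and $u_c=u_a$. Since $u_d\geq u_a+u_b$, both $u_cu_d$ and $u_bu_d$ exceed $u_au_b$. So $Q_{cd}$ and $Q_{bd}$ have larger weight than $P$.

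\emph{Both $c$ and $d$ lie in $Y$.} Then $[Q_{ac}]$ and $[Q_{bd}]$ lie in $T$. The diagrams $Q_{ab}$ and $Q_{cd}$ are formed by merging the same two blocks. They differ only in the names of three half-edges of $v$, so they have the same class. Thus \eqref{wdvv} gives $2[P]\in T$.
\end{proof}

\begin{lem}\label{count}
If a reduced diagram has $r$ quartic vertices and $P\neq\emptyset$, then $|P|\geq r+1$.
\end{lem}

\begin{proof}
This is clear if $r=0$, so let $r\geq1$. At least $2r$ half-edges lie in small blocks, so there are at least $r$ small blocks. If there is a big block, we are done. If there is none, then all $4r$ half-edges of quartic vertices lie in small blocks, and $|P|\geq2r\geq r+1$.
\end{proof}

\section{Preliminaries on homology}\label{prelim}

For a finite set $F$, let $\det F$ be the top exterior power of $\bQ^F$, placed in degree $|F|$. For a finite set $X$ with $2h-2+|X|>0$, define
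$$G_k(h,X)=\bigoplus_\Gamma\big(H_k(\bM_\Gamma)\otimes\det \mathrm{Edges}(\Gamma)\big)_{\Aut\Gamma}.$$
The sum is over stable graphs of genus $h$ with legs $X$, and legs do not count as edges. The differential is the signed sum of the pushforwards that contract one edge. This is the dual of a row of Deligne's weight spectral sequence for the normal crossing compactification $\cM_{h,X}\subset\bM_{h,X}$. That spectral sequence degenerates at the second page, so
\begin{equation}\label{deligne}
H_p(G_k(h,X))\cong \mathrm{gr}^W_{-k}H^{\BM}_{k+p}(\cM_{h,X});
\end{equation}
see \cite{Del}, \cite{GK} and \cite[\S2]{PW}.

\begin{prop}\label{vanishing}
Suppose that $k>0$ and $H_p(G_k(h,X))\neq0$. Let $m=|X|$.
\begin{enumerate}
\item If $h\geq1$, then $2h-2+m\leq k+p$.
\item If $h=0$, then $k$ is even and $m=k/2+p+3$.
\end{enumerate}
In both cases $h+m-1\leq 3k/2+p$.
\end{prop}

\begin{proof}
For $h\geq1$, Harer \cite{Har86} proved that $H^j(\cM_{h,m})=0$ for $j>4h-4+m$. By Poincar\'e duality $H_t^{\BM}(\cM_{h,m})=0$ for $t<2h-2+m$, and (1) follows from \eqref{deligne}.

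The space $\cM_{0,m}$ is the complement of a hyperplane arrangement in $\mathbb C^{m-3}$, so $H^j(\cM_{0,m})$ is pure of weight $2j$. By Poincar\'e duality, \eqref{deligne} can be nonzero only if $k+p=2(m-3)-j$ and $k=2(m-3-j)$ for some $j$. Then $j=p$, which gives (2).

The last assertion follows from $h-1\leq2h-2$ in case (1), and from $k\geq2$ in case (2).
\end{proof}

Call a moving vertex \emph{basic} if it is of one of the following two kinds:
\begin{enumerate}
\item[(a)] $g_v=0$ and $x_v$ is the fundamental class, so that $k_v=2|L_v|-6$;
\item[(b)] $g_v\geq1$ and $k_v\geq 2g_v-2+|L_v|$.
\end{enumerate}
For a basic vertex we have
\begin{equation}\label{cost}
c_v=k_v+1=3\ \text{ if $v$ is quartic},\qquad c_v\leq k_v\ \text{ otherwise}.
\end{equation}

\begin{prop}\label{span}
For $i>0$, the quotient $H_i(\bMgn)/T$ is spanned by classes of diagrams whose moving vertices are basic.
\end{prop}

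\begin{proof}
By Lemma \ref{rigid}, it is enough to show that $H_*(\bMgn)$ is spanned by decorated graphs in which each vertex is basic or is trivalent of genus zero. We use induction on $3g-3+n$. For $g=0$ this is Keel's theorem that the classes of closed strata span \cite{Keel}. Let $g\geq1$, and consider a class of degree $k$. If $k\geq2g-2+n$, the graph with one vertex will do. If $k<2g-2+n$, then $H_k^{\BM}(\cM_{g,n})=0$ as in the proof above, so $H_0(G_k(g,[n]))=0$. The class is then a sum of classes of decorated graphs with one edge. We apply the inductive hypothesis at each of their vertices.
\end{proof}

\section{Proof of generation}\label{generation}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{span} and Lemma \ref{straighten}, the quotient $H_i(\bMgn)/T$ is spanned by reduced diagrams with basic vertices. We show that every such diagram has $g\leq i$.

If $P=\emptyset$, the diagram is a single vertex of genus $g\geq2$, and $i\geq2g-2\geq g$. Otherwise let $r$ be the number of quartic vertices. By \eqref{genus}, \eqref{cost} and Lemma \ref{count},
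$$g=1-|P|+\sum_vc_v\leq 1-(r+1)+(i+r)=i.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{fingen}]
We use induction on $3g+n$. If $g>i$, Theorem \ref{main} applies. Suppose instead that $g\leq i$ and $g+n>3i/2+1$. Take a diagram with basic vertices. By \eqref{cost} we have $c_v\leq3k_v/2$ for all $v$, so \eqref{genus} gives
$$|P|\leq 3i/2+1-g<n.$$
Some block therefore contains two markings. By connectedness it also contains a half-edge, so it is big. We may represent the corresponding point class by a curve on which these two markings lie on a rational tail. Then $[P]$ comes from $H_i(\bM_{g,n-1})$ by the action of $\FSop$. Proposition \ref{span} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{applications}]
For (1), dualize Theorem \ref{main} and apply it in genus $g,g-1,\dots,i+1$. The image is invariant because the same curve is attached at each of the $g-i$ points.

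For (2), let $Z$ be the subvariety. Its class in $H^{2c}(\bMgn)$ is nonzero, because the coarse moduli space is projective. The map that attaches $E_1,\dots,E_{g-2c}$ induces the injection of (1). So the pullback of $[Z]$ is nonzero, and the image of the map meets $Z$.

For (3), we repeat the proof of Theorem \ref{main} with tautological Chow groups in place of homology. We give a cycle of dimension $d$ the degree $2d$, and let $T$ be the image under $\tau_*$ of the tautological classes. Three inputs must be checked.

First, Keel's theorem and the relation \eqref{wdvv} hold in Chow groups.

Second, the rigid components in Lemma \ref{rigid} may be represented by zero-dimensional strata. Any two zero-dimensional strata of $\bM_{h,m}$ are joined by a chain of families over $\bM_{0,4}$, because trivalent graphs of a given type are connected by Whitehead moves. So they define the same Chow class. For $h\geq1$ one of them has a nodal elliptic tail, or is itself the nodal curve if $(h,m)=(1,1)$. The nodal curve is rationally equivalent to $E$ in $\bM_{1,1}$. Thus Lemma \ref{rigid} holds.

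Third, for $h\geq1$, every monomial of codimension at least $h$ in the $\psi$ and $\kappa$ classes on $\bM_{h,m}$ is a sum of pushforwards of tautological classes from boundary strata \cite[Proposition 2]{FP05}. A monomial of smaller codimension has dimension at least $2h-2+m$, so it defines a basic vertex. This replaces Harer's theorem in the proof of Proposition \ref{span}.
\end{proof}

\section{Proof of stability}\label{syzygies}

We resolve $H_i(\bMgn)$ by a complex in which the moving and rigid parts can be treated separately.

A \emph{colored graph} is a stable graph $\Gamma$ with a set $F$ of edges, called black. The other edges are white. Define
$$C_k(h,X)=\bigoplus_{(\Gamma,F)}\big(H_k(\bM_\Gamma)\otimes\det F\big)_{\Aut(\Gamma,F)},$$
summing over colored graphs of genus $h$ with legs $X$. The differential is $d'-d''$. Here $d'$ is the signed sum of the maps that contract one black edge, and $d''$ is the signed sum of the maps that make one black edge white. These operations commute for different edges, so $(d'-d'')^2=0$. Let $\varepsilon:C_k(h,X)\to H_k(\bM_{h,X})$ be the pushforward on summands with $F=\emptyset$, and zero on the others. It is a chain map.

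\begin{lem}\label{resolution}
The map $\varepsilon$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
Filter by the number of edges of $\Gamma$. On the associated graded complex only $d''$ remains. The summand belonging to $\Gamma$ is
$$\big(H_k(\bM_\Gamma)\otimes\textstyle\bigwedge^\bullet\bQ^{\mathrm{Edges}(\Gamma)}\big)_{\Aut\Gamma}$$
with the Koszul differential. It is acyclic if $\Gamma$ has an edge. So the inclusion of the summand without edges is a quasi-isomorphism, and $\varepsilon$ is a left inverse to it.
\end{proof}

The tail map $\tau_x$ lifts to $C_k$. The lift turns the leg $x$ into a white edge leading to a new vertex of genus one, decorated by the class of a point. These lifts commute with one another, with the differential, and with $\varepsilon$.

\begin{proof}[Proof of Theorem \ref{stability}]
By Lemma \ref{resolution}, $K_\bullet(i;g,n)$ is quasi-isomorphic to the total complex $D$ of
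$$\bigoplus_{q\geq0}\big(C_i(g-q,[n+q])\otimes\sgn\big)_{\bS_q},$$
in which the $q$th summand is shifted up by $q$. We call the last $q$ markings \emph{extra}. The complex $D$ is finite dimensional.

\emph{Step 1: a filtration.} By the K\"unneth formula, $D$ is spanned by decorated colored graphs. Cutting all white edges breaks such a graph into stable graphs, which we call \emph{clusters}. A cluster is \emph{moving} if its decorations have positive total degree. There is at least one moving cluster, since $i>0$. Write $g_v$, $L_v$ and $k_v$ for the genus, the set of legs, and the total degree of a moving cluster $v$. We filter $D$ by
$$\delta=\sum_{v\text{ moving}}\big(3g_v-3+|L_v|\big).$$

Contracting a black edge preserves $\delta$. So does attaching a tail, and so does whitening an edge of a cluster that is not moving. Whitening an edge of a moving cluster replaces it by one or two clusters, and the sum of their dimensions $3g_v-3+|L_v|$ is one less than before. Each of these dimensions is nonnegative, so $\delta$ strictly decreases. Thus the differential of $\operatorname{gr}D$ is obtained by dropping the terms that whiten an edge of a moving cluster.

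\emph{Step 2: the associated graded complex.} Delete the moving clusters from a decorated colored graph. What remains falls into connected pieces. A piece is either a colored graph decorated in degree zero, or a bare white edge or leg. The pieces determine a partition $P$ of $[n]\sqcup\bigsqcup_vL_v$, which may have singleton blocks. The piece belonging to a block $Y$ has some genus $h_Y$ and some number $e_Y$ of extra markings. As in \eqref{genus},
\begin{equation}\label{genus2}
g=1-|P|+\sum_v\big(g_v+|L_v|-1\big)+\sum_{Y\in P}(h_Y+e_Y).
\end{equation}

To include the bare pieces, set $C_0(0,X)=\bQ$ if $|X|=2$, and $C_0(0,X)=0$ if $|X|=1$. For a nonempty set $Y$ and $s\geq0$, let $R_s(Y)$ be the total complex of
$$\bigoplus_{h+e=s}\big(C_0(h,Y\sqcup[e])\otimes\sgn\big)_{\bS_e},$$
with the $e$th summand shifted up by $e$, and with the tail maps at the $e$ extra markings as second differential. The tail map sends a bare leg to the graph with a single vertex of genus one.

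The differential of $\operatorname{gr}D$ preserves the data $(g_v,L_v,k_v)$, the partition $P$, and the numbers $s_Y=h_Y+e_Y$. On a moving cluster it acts by contracting edges, and on a piece it acts as in $R_{s_Y}(Y)$. Therefore $\operatorname{gr}D$ is a direct sum of complexes
\begin{equation}\label{graded}
\Big(\bigotimes_vG_{k_v}(g_v,L_v)\otimes\bigotimes_{Y\in P}R_{s_Y}(Y)\Big)_{A},
\end{equation}
where $A$ is the finite group of symmetries of these data.

\emph{Step 3: the homology of $R_s(Y)$.} By Lemma \ref{resolution}, we may replace each nonzero $C_0(h,Y\sqcup[e])$ by $\bQ$. The group $\bS_e$ then acts trivially, and each tail map becomes the identity. The terms with $e\geq2$ vanish because of the sign representation. For $s\geq1$ we are left with the terms $(h,e)=(s-1,1)$ and $(s,0)$. Both equal $\bQ$, and the map between them is an isomorphism. So $R_s(Y)$ is acyclic for $s\geq1$. The homology of $R_0(Y)$ is concentrated in degree zero.

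\emph{Step 4: the bound.} Suppose that $H_p(D)\neq0$. Then one of the complexes \eqref{graded} has nonzero homology in degree $p$. Coinvariants of finite groups are exact over $\bQ$. So by Step 3 and the K\"unneth formula, all $s_Y$ vanish, and there are integers $p_v$ with
$$\sum_vp_v=p,\qquad H_{p_v}(G_{k_v}(g_v,L_v))\neq0 .$$
If $P\neq\emptyset$, then \eqref{genus2} and Proposition \ref{vanishing} give
$$g\leq\sum_v\big(g_v+|L_v|-1\big)\leq\sum_v\big(3k_v/2+p_v\big)=3i/2+p.$$
If $P=\emptyset$, there is a single cluster, of genus $g\geq2$, and $g\leq2g-2\leq i+p$. This proves the first assertion.

For $g>3i/2+1$ it shows that $K_2\to K_1\to K_0\to0$ is exact. The dual of the first map sends $\beta$ to a nonzero multiple of the part of $\tau^*\beta$ that is antisymmetric in the last two markings. This gives the second assertion.
\end{proof}

\section{Further questions}\label{questions}

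\subsection{The optimal range}
Is $\tau_*$ surjective on $H_i(\bMgn)$ for all $0<i<2g-2$? By Proposition \ref{failure} this would be best possible.

An improvement requires a further idea. Lemma \ref{straighten} divides only by $2$, and over $\mathbb Z[1/2]$ the relations that we use give nothing better. To see this, evaluate rigid vertices and edges in the Frobenius algebra $\mathbb F_3[t]/(t^3)$, whose trace is the coefficient of $t^2$. Assign to a quartic vertex the symmetric form that is $1$ on permutations of $(t,t,t^2,t^2)$ and $0$ on all other quadruples of monomials. This evaluation satisfies \eqref{wdvv}, and it kills tails because the handle element is $3t^2=0$. Now take $r$ quartic vertices, each with a loop, and put their remaining half-edges in one block together with a marking labeled $t^2$. This diagram has $g=i=2r$ and evaluates to $1$.

\subsection{Relations and torsion}
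Does Theorem \ref{stability} hold for $g>i+p$? Theorem \ref{main} is the case $p=0$. What is the range of surjectivity for the integral homology of the stack? Our arguments use weights, and say nothing about torsion.

\begin{thebibliography}{FP05}

\bibitem[AC]{AC} E.~Arbarello and M.~Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES \textbf{88} (1998), 97--127.

\bibitem[CLP]{CLP} S.~Canning, H.~Larson and S.~Payne, \emph{Extensions of tautological rings and motivic structures in the cohomology of $\bMgn$}, Forum Math. Pi \textbf{12} (2024).

\bibitem[CE]{CE} T.~Church and J.~Ellenberg, \emph{Homology of FI-modules}, Geom. Topol. \textbf{21} (2017), 2373--2418.

\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57, and \textbf{44} (1974), 5--77.

\bibitem[EG]{EG} J.~Ebert and J.~Giansiracusa, \emph{Pontrjagin--Thom maps and the homology of the moduli stack of stable curves}, arXiv:0712.0702.

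\bibitem[FP00]{FP00} C.~Faber and R.~Pandharipande, \emph{Hodge integrals and Gromov--Witten theory}, Invent. Math. \textbf{139} (2000), 173--199.

\bibitem[FP05]{FP05} C.~Faber and R.~Pandharipande, \emph{Relative maps and tautological classes}, J. Eur. Math. Soc. \textbf{7} (2005), 13--49.

\bibitem[GK]{GK} E.~Getzler and M.~Kapranov, \emph{Modular operads}, Compositio Math. \textbf{110} (1998), 65--126.

\bibitem[GV]{GV} T.~Graber and R.~Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. \textbf{130} (2005), 1--37.

\bibitem[H85]{Har85} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985), 215--249.

\bibitem[H86]{Har86} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. \textbf{84} (1986), 157--176.

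\bibitem[Kee]{Keel} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. \textbf{330} (1992), 545--574.

\bibitem[Pay]{Pay} S.~Payne, \emph{On the Hodge and Tate conjectures for moduli spaces of curves}, arXiv:2605.20453.

\bibitem[PW]{PW} S.~Payne and T.~Willwacher, \emph{Weight 2 compactly supported cohomology of moduli spaces of curves}, Duke Math. J. \textbf{173} (2024).

\bibitem[Pik]{Pik} M.~Pikaart, \emph{An orbifold partition of $\overline M{}_g^n$}, in The moduli space of curves, Progr. Math. \textbf{129}, Birkh\"auser, 1995, 467--482.

\bibitem[Put]{Put} A.~Putman, \emph{Stability in the homology of congruence subgroups}, Invent. Math. \textbf{202} (2015), 987--1027.

\bibitem[Tos]{Tos} P.~Tosteson, \emph{Stability in the homology of Deligne--Mumford compactifications}, arXiv:1801.03894.

\bibitem[Wah]{Wahl} N.~Wahl, \emph{Homological stability for mapping class groups of surfaces}, in Handbook of Moduli, Vol.~III, International Press, 2013, 547--583.

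\end{thebibliography}

\end{document}
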